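\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\begin{document}

\title{Failure of interior $HW^{1,q}$ estimates for divergence degenerate elliptic systems with Uhlenbeck structure in Carnot groups\thanks{\textbf{AMS Classification}: Primary 35H20. Secondary: 35J47, 35B65, 49N60. \textbf{Keywords}: Carnot groups, subelliptic systems, Uhlenbeck structure, singular minimizers.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
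Let $X_1,\dots,X_m$ be the generators of a Carnot group. We study the system
\[
\sum_{i=1}^{m}X_i\Big(\frac{F'(|Xu|)}{|Xu|}\,X_iu^\alpha\Big)=0,\qquad \alpha=1,\dots,N,
\]
where $F$ is convex with $p$-growth. In Euclidean space its weak solutions are $C^{1,\alpha}$, by Uhlenbeck's theorem. We prove that this theorem is false in Carnot groups. For every large $p$ we construct a group, a small log-periodic perturbation $F$ of $s^p/p$, and a local minimizer whose horizontal gradient is unbounded and, for some finite $q$, not locally in $L^q$. Hence the interior $HW^{1,q}$ estimates known for linear systems do not extend to this class, even when the datum is zero and there is no dependence on the point.
\end{abstract}

\section{Introduction}

Let $X_1,\dots,X_m$ be the left invariant vector fields that generate the Lie algebra of a Carnot group $\mathbb G$, and write $Xu=(X_1u,\dots,X_mu)$. The linear theory of operators built from such fields, which goes back to H\"ormander \cite{H} and Rothschild--Stein \cite{RS}, closely parallels the elliptic one. This is true also for systems. Shores \cite{Sh} proved that solutions of constant coefficient systems are smooth. From the resulting bound on $Xu$, Zhu, Bramanti and Niu \cite{ZBN} derived interior $HW^{1,q}$ estimates, for all $2\le q<\infty$, when the coefficients are in $VMO$.

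For nonlinear \emph{equations} the parallel persists. The horizontal gradient is H\"older continuous for quadratic growth in every Carnot group (Capogna \cite{C}), for $p$-growth in the Heisenberg group (Zhong \cite{Z}, Mukherjee--Zhong \cite{MZ}), and for $p$-growth in step two (Citti--Mukherjee \cite{CM}). See \cite{MZZ} for Calder\'on--Zygmund estimates and \cite{CCZ} for a survey. For nonlinear \emph{systems} in divergence form, the results of \cite{CG}, \cite{Fo}, \cite{Sh} give regularity outside a closed null set.

General systems have singular solutions already in $\R^n$, as Ne\v cas \cite{N} and \v Sver\'ak--Yan \cite{SY} showed for uniformly convex functionals. The main class for which singularities are excluded is that of functionals $\int F(|Du|)$, by the theorem of Uhlenbeck \cite{U}; see \cite{DSV} for general growth. Her gradient bound is the basis of the nonlinear Calder\'on--Zygmund theory for systems \cite{DM}, where it has the role that Shores' bound has in \cite{ZBN}. So the natural question is whether $Xu$ is locally bounded for solutions $u:\Omega\subset\mathbb G\to\R^N$ of
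\begin{equation}\label{sys}
\sum_{i=1}^{m}X_i\Big(\frac{F'(|Xu|)}{|Xu|}\,X_iu\Big)=0 ,
\end{equation}
or at least belongs to every $L^q_{loc}$ with $q<\infty$. We show that both statements are false (Theorem \ref{main}). To our knowledge, this is the first singular solution of a system with Uhlenbeck structure in a Carnot group.

The solution is a small perturbation of the projection onto a block $x\in\R^l$ of horizontal variables. To first order, the perturbation solves a nonlinear system of Lam\'e type,
\begin{equation}\label{lame}
\sum_iX_i^2\hat w+\mu\,Y\beta\big(l^{-1}\dv\hat w\big)=0,\qquad \dv\hat w=\sum_{i=1}^lY_i\hat w_i .
\end{equation}
Here $Y=(Y_1,\dots,Y_l)$ are the fields that act on $x$, and the increasing function $\beta$ describes $F$. For commuting fields, the divergence of \eqref{lame} is a scalar equation with a maximum principle. We destroy this principle by adding many vertical variables of different degrees. As $l\to\infty$, system \eqref{lame} becomes a parabolic system in which $-\log|x|$ is the time. Its linear part is encoded in a rational function that we can prescribe almost at will. We choose this function so that there is a nondegenerate solution growing linearly in time. We then return to finite $l$, and finally to \eqref{sys}.

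Obtaining parabolic problems as limits of elliptic ones in high dimension is a known idea, see Perelman \cite[\S6]{P} and Davey \cite{Da}. Our last step adapts the Galerkin construction of the degree for operators of monotone type \cite{Br}.

Section 2 contains the definitions and the statements. Section 3 solves the limit problem. Section 4 proves weighted estimates that are uniform in $l$. These are used in Section 5 to solve \eqref{lame}, and Section 6 completes the proof.

\section{Preliminaries and statement of the results}

\subsection{Background on Carnot groups}

Consider on $\R^n$ dilations $\delta_\lambda(x)=(\lambda^{\alpha_1}x_1,\dots,\lambda^{\alpha_n}x_n)$, with positive integer exponents, the smallest of which is $1$. Put $Q=\sum\alpha_i$.

\begin{definition}
Smooth vector fields $X_1,\dots,X_m$ form a \emph{homogeneous H\"ormander system} if they are linearly independent over $\R$, satisfy $X_i(f\circ\delta_\lambda)=\lambda(X_if)\circ\delta_\lambda$, and generate a Lie algebra of rank $n$ at every point. They are the generators of a \emph{homogeneous Carnot group} if, in addition, they are left invariant for a group law of which the $\delta_\lambda$ are automorphisms.
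\end{definition}

Such fields are divergence free. We denote by $HW^{1,q}(\Omega;\R^N)$ the space of $u\in L^q$ with $Xu\in L^q$, and $|Xu|^2=\sum_{i,\alpha}|X_iu^\alpha|^2$. The embedding $HW^{1,q}_{loc}\subset L^q_{loc}$ is compact for $1<q<\infty$, by the subelliptic estimates of \cite{RS}. We need Folland's lifting theorem \cite{F}, in the form given in \cite{BB}.

\begin{theorem}[Lifting]\label{lift}
Given a homogeneous H\"ormander system with $Q>2$, there is a homogeneous Carnot group on $\R^n\times\R^{n'}$, of step $\max\alpha_i$, whose generators are $X_i+R_i$, where $R_i$ differentiates only the added variables. Its dilations act on $\R^n$ as $\delta_\lambda$.
\end{theorem}

\subsection{Assumptions and known results}

\textbf{Assumption (U).} Let $p>2$ and $0<\vartheta\le\frac12$. We require $F(0)=0$ and
\[
F'(s)=s^{p-1}e^{\chi(\log s)},\qquad |\chi|\le\vartheta,\qquad |\chi'|\le\vartheta(p-2),
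\]
where $\chi$ is smooth and periodic.

\medskip
Then $p/2\le sF''(s)/F'(s)\le2p$, so $F$ is convex and \eqref{sys} has the growth and ellipticity of the $p$-Laplace system. A \emph{weak solution} is a map in $HW^{1,p}_{loc}$ that satisfies \eqref{sys} in distributions. By convexity it is a local minimizer of $\int F(|Xu|)$. If $X$ is the Euclidean gradient, Assumption (U) implies that all weak solutions are in $C^{1,\alpha}_{loc}$, see \cite{U}, \cite{DSV}.

We will use two general results.

\begin{theorem}[{Lavrentiev--Mergelyan, \cite[Thm. 20.5]{Ru}}]\label{lav}
If $K\subset\mathbb C$ is compact, with empty interior and connected complement, then the polynomials in $z$ are dense in $C(K)$.
\end{theorem}

\begin{theorem}[{Ekeland, \cite[Thm. 2]{E}}]\label{eke}
Let $\mathcal F$ be a continuous, G\^ateaux differentiable map between Banach spaces. Suppose that on the closed ball of radius $R$ about $\mathbf w^*$ its derivative has a right inverse of norm at most $C$. If $\|\mathcal F(\mathbf w^*)\|<R/C$, then $\mathcal F$ has a zero $\mathbf w$ in this ball, with $\|\mathbf w-\mathbf w^*\|\le2C\|\mathcal F(\mathbf w^*)\|$.
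\end{theorem}

\subsection{Statement of the result}

\begin{theorem}\label{main}
For every $\vartheta\in(0,\frac12]$ there are an integer $D$ and a number $p_0$ with the following property. For each $p\ge p_0$ there exist a homogeneous Carnot group $\mathbb G$ of step $D$, an integer $N$ and $\gamma_0<1$ such that, for every $\gamma\in(\gamma_0,1)$, one can find $F$ satisfying Assumption (U) and a nonconstant weak solution $u\in HW^{1,p}_{loc}(\mathbb G;\R^N)$ of \eqref{sys} with
\begin{equation}\label{self}
u\circ\delta_\lambda=\lambda^\gamma u\qquad\text{for }\lambda=e^{-2\pi/D}.
\end{equation}
Moreover, there is $q<\infty$ such that $|Xu|$ is not in $L^q$ on any neighborhood of the origin.
\end{theorem}

Since the right-hand side of \eqref{sys} is zero, we get at once:

\begin{corollary}
In Carnot groups, local minimizers of $\int F(|Xu|)$ under Assumption (U) need not be locally Lipschitz. The implication
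\[
|f|^{1/(p-1)}\in L^q\ \Longrightarrow\ u\in HW^{1,q}_{loc}
\]
for system \eqref{sys} with right-hand side $\sum X_if^i$ can fail for all large $q$.
\end{corollary}

The construction takes place on a quotient of $\mathbb G$. Fix odd integers $1=d_0,d_1,\dots,d_J$, an even integer $D>\max d_j$, and real numbers $a_0,\dots,a_J$. Use the variables $x^0,\dots,x^J\in\R^l$ and $y\in\R$, of degrees $d_0,\dots,d_J$ and $D$. Write $x=x^0$ and $r=|x|$. For $1\le i\le l$ and $1\le j\le J$ set
\begin{equation}\label{fields}
\begin{gathered}
Y_i=\sum_{k=0}^Jr^{d_k-1}\partial_{x^k_i}+\Big(\sum_{k=0}^Ja_kr^{D-1-d_k}x^k_i\Big)\partial_y,\\
Z^j_i=r^{d_j-1}\partial_{x^j_i},\qquad Z^0_i=r^{D-2}x_i\,\partial_y .
\end{gathered}
\end{equation}
All powers of $r$ are even, so these fields are polynomial. Repeated brackets of $Y_1$ with $Z^0_1$ give $\partial_y$, and those with $Z_i^j$ give $\partial_{x_i^j}$ modulo $\partial_y$. Hence \eqref{fields} is a homogeneous H\"ormander system. From now on $X$ denotes this system, and $L=\sum X_i^2$.

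\begin{theorem}\label{model}
For every $\vartheta\in(0,\frac12]$ the numbers $J,d_j,a_j,D$ can be chosen so that, for each large $p$ and a suitable $l=l(p)$, the conclusions of Theorem \ref{main} hold for the fields \eqref{fields}, with $N=l$ and $q=Q/(1-\gamma)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{model}]
Lift the fields by Theorem \ref{lift}, and regard $u$ as independent of the added variables. Both $X_i$ and $X_i+R_i$ are divergence free. So, for a test map $\varphi$, the integral of $R_i\varphi$ over the added variables vanishes. It follows that $(X_i+R_i)u=X_iu$ weakly. It also follows that the weak formulation on $\mathbb G$, tested with $\varphi$, is the one on $\R^n$ tested with the fiber integral of $\varphi$. The other assertions are unaffected by the lifting.
\end{proof}

\begin{remark}
The modulation $\chi$ can be arbitrarily small in the sense of Assumption (U), but our proof needs it. We do not decide the case of the exact power $F(s)=s^p/p$. The numbers $D$ and $p_0$ are not explicit, and we make no claim about groups of small step.
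\end{remark}

\textbf{Dependence of constants.} In Sections 4 and 5, $c$, $C$ and $O(\cdot)$ depend only on the choices made in Section 3, not on $p$ or $l$. In Section 6 they may depend on $p$ and $l$, but not on the parameter $\varepsilon$.

\section{A limit problem of parabolic type}

Let $t\in\R/2\pi\mathbb Z$ and $\xi\in\R$. We write $\langle\cdot\rangle$ for the mean with respect to $dt/2\pi$ and the standard Gaussian measure in $\xi$, and $\|\cdot\|$ for the corresponding $L^2$ norm. Let $H_n$ be the orthonormal Hermite polynomials, and put $f_{n,k}=\langle fH_ne^{-ikt}\rangle$. The operator $\mathcal N=-\partial_\xi^2+\xi\partial_\xi$ multiplies $f_{n,k}$ by $n$, and $(\partial_\xi f)_{n,k}=\sqrt{n+1}\,f_{n+1,k}$. Set
\[
\phi(s)=(\sin s,\cos s,\sin3s),\qquad \beta_\theta(s)=s+\theta\cdot\phi(s)\quad(\theta\in\R^3),\qquad v_*=A\xi\cos t,
\]
\[
\mathcal Iv=(v_{0,0},\operatorname{Re}v_{1,1},\operatorname{Im}v_{1,1}),\qquad
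\mathcal Jb=(b_{1,0},\operatorname{Re}b_{2,1},\operatorname{Im}b_{2,1}),
\]
where $A>0$ will be fixed below.

Given $c_0=0$, $c_1,\dots,c_J>0$ and $\iota\in\{0,1\}$, consider
\begin{equation}\label{1d}
(\partial_t+\mathcal N+c_j)g_j=a_j\partial_\xi b-\iota\delta_{j0},\qquad v=\sum_{j=0}^Jg_j,\qquad \mathcal Iv=\iota\,\mathcal Iv_* .
\end{equation}
Put $\Phi(z)=\sum_ja_j/(z+c_j)$. Taking coefficients in \eqref{1d}, we find $a_0b_{1,0}=\iota$, and $v_{n,k}=\Phi(n+ik)\sqrt{n+1}\,b_{n+1,k}$ for $(n,k)\ne(0,0)$. Therefore, if $a_0$ and $\Phi(1+i)$ are not zero,
\begin{equation}\label{red}
v=\iota v_*+Tb,\qquad \mathcal Jb=\iota\mathcal J^0 .
\end{equation}
Here $\mathcal J^0\in\R^3$ is defined by $\mathcal J^0_1=1/a_0$ and $\mathcal J_2^0+i\mathcal J^0_3=A/(2\sqrt2\,\Phi(1+i))$. The operator $T$ is given by $(Tb)_{n,k}=\Phi(n+ik)\sqrt{n+1}\,b_{n+1,k}$, except that this coefficient is zero for $(n,k)=(0,0),(1,\pm1)$.

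Let $I=[0.6,0.8]\cup[1.2,\infty)$. Note that $I+I\subset I$ and $I+1\subset I$.

\begin{lemma}\label{design}
There are $A>0$, distinct rationals $c_1,\dots,c_J\in[0.6,0.7]$, reals $a_j$ with $\sum a_j=0$, a vector $\theta^*$ with $\sup|\theta^*\cdot\phi'|<\vartheta$, and $v^*\in L^2$, such that the following holds with $\psi^*=\phi(t+v^*)$.

(i) \eqref{red} holds with $\iota=1$, $v=v^*$ and $b=v^*+\theta^*\cdot\psi^*$.

(ii) If $\mathsf m(t,\xi)$ is measurable, $|\mathsf m|\le2$, and \eqref{red} holds with $\iota=0$ and $b=\mathsf mv+\theta\cdot\psi^*$, then $v=0$ and $\theta=0$.

(iii) $\sqrt{n+1}\,|\Phi(n+s+ik)|\le\frac14$ for all $s\in I$ and all integers $n\ge0$ and $k$.
\end{lemma}

\begin{proof}
Define the matrix $M$ by $M\theta=\mathcal J(\theta\cdot\phi(t+v_*))$. For $b=\phi(t+v_*)$, Gaussian integration by parts gives
\[
b_{1,0}=A\langle\phi'(t)\cos t\rangle+O(A^2),\qquad
\sqrt2\,b_{2,1}=A^2\langle\phi''(t)\cos^2t\;e^{-it}\rangle+O(A^3).
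\]
The three vectors
\[
\langle\phi'\cos t\rangle=(\tfrac12,0,0),\qquad\langle\phi''\cos^3t\rangle=(0,-\tfrac38,0),\qquad
\langle\phi''\cos^2t\sin t\rangle=(-\tfrac18,0,-\tfrac98)
\]
are independent. So we can fix $A$ small with $M$ invertible. Then fix $\theta^0$ with $\sup|\theta^0\cdot\phi'|<\vartheta$ and with all components of $M\theta^0$ different from zero.

The set $\Sigma=(\{0,1\}\cup I)+i\mathbb Z$ is closed and has empty interior and connected complement. The points $0$ and $1\pm i$ are isolated in it. Define $f$ on $\Sigma$ as follows. It vanishes outside these three points, it satisfies $f(\bar z)=\overline{f(z)}$, and the values $a_0=f(0)$ and $\Phi(1+i)=f(1+i)/((1+i)(2+i))$ would give $\mathcal J^0=M\theta^0$.

Let $\varepsilon_0>0$ and $c=2/3$. Apply Theorem \ref{lav} to the image of $\Sigma\cup\{\infty\}$ under $z\mapsto1/(z+c)$. We obtain coefficients $P_1,\dots,P_J$, real after symmetrization, such that
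\[
\sup_\Sigma\Big|(z+1)\sum_{k=1}^JP_k(z+c)^{-k}-f(z)\Big|<\varepsilon_0 .
\]
This inequality persists if $(z+c)^{k}$ is replaced by $(z+c_1)\cdots(z+c_k)$, with distinct rationals $c_j$ close to $c$. Put
\[
\Phi(z)=\frac1z\sum_{k=1}^J\frac{P_k}{(z+c_1)\cdots(z+c_k)}=\sum_{j=0}^J\frac{a_j}{z+c_j}.
\]
Then $\sum a_j=0$, because $\Phi=O(z^{-2})$ at infinity. Also $|z(z+1)\Phi-f|<\varepsilon_0$ on $\Sigma$. Hence $\|T\|\le\varepsilon_0$, $\mathcal J^0=M\theta^0+O(\varepsilon_0)$, and (iii) holds if $\varepsilon_0\le1/8$. The constants in $O(\varepsilon_0)$ depend only on $A$ and $\theta^0$.

For $\theta$ near $\theta^0$, the equation $v=v_*+T(v+\theta\cdot\phi(t+v))$ is solved by contraction. The solution is continuous in $\theta$ and satisfies $\|v-v_*\|=O(\varepsilon_0)$. Since $\mathcal Jv_*=0$, the function $b=v+\theta\cdot\phi(t+v)$ has $\mathcal Jb=M\theta+O(\varepsilon_0)$. Brouwer's theorem gives $\theta^*=\theta^0+O(\varepsilon_0)$ with $\mathcal Jb=\mathcal J^0$. This is (i).

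In (ii), the first equation of \eqref{red} gives $\|v\|\le C\varepsilon_0|\theta|$. The second then gives $|M\theta|\le C\varepsilon_0|\theta|$. For small $\varepsilon_0$ both $\theta$ and $v$ vanish.
\end{proof}

We now fix the fields \eqref{fields}. Take $J$ and $a_j$ from Lemma \ref{design}. Take an even $D\ge20$ such that all the numbers $c_jD$ are even integers, and put $d_j=1+c_jD$. Then
\begin{equation}\label{rates}
(d_j+d_k)/D\in I\qquad\text{whenever }(j,k)\ne(0,0).
\end{equation}

The actual limit of \eqref{lame} contains further variables $\eta=(\zeta_1,\dots,\zeta_K)$. The next lemma shows that they do no harm. Write $\zeta_0=\xi$ and $\zeta=(\xi,\eta)$, and let
\[
\mathcal O=-\sum A_{\nu\nu'}\partial_\nu\partial_{\nu'}+\sum m_\nu\zeta_\nu\partial_\nu .
\]
Here $(A_{\nu\nu'})$ is a constant positive definite matrix, $A_{00}=m_0=1$, and $m_\nu\in I$ for $\nu\ge1$. Let $\Lambda_j$ be constant vector fields in $\zeta$ with $\Lambda_j\xi=a_j$. Let $\mathcal X=L^2(e^{-|\zeta|}dt\,d\zeta)$. We extend $\mathcal I$ to $\mathcal X$ by averaging in $\eta$ against the standard Gaussian.

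\begin{lemma}\label{rigid}
Let $|\mathsf m(t,\xi)|\le2$. Suppose that $g_0,\dots,g_J\in\mathcal X$ and $\theta\in\R^3$ satisfy, with $v=\sum g_j$,
\begin{equation}\label{limit}
(\partial_t+\mathcal O+c_j)g_j=\Lambda_j(\mathsf mv+\theta\cdot\psi^*)-\iota\delta_{j0},\qquad\mathcal Iv=\iota\,\mathcal Iv_* .
\end{equation}
If $\iota=0$, then $g=0$ and $\theta=0$. If $\iota=1$ and $\mathsf m=1$, then $v=v^*$ and $\theta=\theta^*$.
\end{lemma}

\begin{proof}
Suppose $g\in\mathcal X$ solves the differential equations in \eqref{limit} with $c_j+s$ in place of $c_j$, where $s\ge0$. Then $\nabla_\zeta g\in L^2_{loc}$, by local parabolic regularity. Test with $g_j\,e^{-\sqrt{1+|\zeta|^2}}\chi_0^2(\zeta/R)$, where $\chi_0$ is a cutoff, and let $R\to\infty$. The drift produces a nonnegative term and terms bounded by $C\|g\|_{\mathcal X}^2$. So
\begin{equation}\label{en}
\|\nabla_\zeta g\|^2_{\mathcal X}+s\|g\|_{\mathcal X}^2\le C(\|g\|_{\mathcal X}^2+|\theta|^2+\iota),
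\end{equation}
with $C$ independent of $s$.

Now $\mathsf m$ and $\psi^*$ do not depend on $\eta$, and $[\partial_\nu,\mathcal O]=m_\nu\partial_\nu$. Hence, for $\alpha\neq0$, the derivative $\partial_\eta^\alpha g$ solves the same equations with $\theta=0$, $\iota=0$ and $s=\sum\alpha_\nu m_\nu\in I$. By induction and \eqref{en}, all these derivatives lie in $\mathcal X$, and they vanish when $|\alpha|$ is large.

Suppose $g$ depends on $\eta$, and let $\tilde g$ be a nonzero derivative $\partial^\alpha_\eta g$ of maximal order. It is independent of $\eta$. With $\tilde v=\sum\tilde g_j$ we get
\[
(n+s+ik+c_j)(\tilde g_j)_{n,k}=a_j\sqrt{n+1}\,(\mathsf m\tilde v)_{n+1,k}.
\]
Lemma \ref{design}(iii) gives $\|\tilde v\|\le\frac12\|\tilde v\|$. So $\tilde v=0$ and $\tilde g=0$, a contradiction.

Thus $g$ solves \eqref{1d}, and we apply Lemma \ref{design}(i) and (ii). When $\iota=0$ we get $b=0$, hence $g_j=0$ for $j\ge1$, and finally $g_0=v=0$.
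\end{proof}

\section{Weighted estimates, uniform in the dimension}

\subsection{Invariant coordinates}

For $0\le j,k\le J$ let $S_{jk}=1+\delta_{jk}$, except that $S_{00}=1$. Put
\[
G^*_{jk}=\frac{2S_{jk}}{d_j+d_k}=2\int_0^\infty e^{-sd_j}S_{jk}e^{-sd_k}ds,\qquad
\Gamma=1+\sum a_ja_kG^*_{jk},\qquad d=\sum d_j .
\]
The matrices $S$ and $G^*$ are positive definite. Given $p$, we set
\[
\mu=p-2,\qquad l=\lfloor\mu^2/(D\Gamma)\rfloor .
\]
We always assume $p$ large. The notation $l\to\infty$ refers to a sequence $p\to\infty$. Note that $\mu/\sqrt l\to\sqrt{D\Gamma}$ and $Q=ld+D$.

Let $U$ be the open set where $x^0,\dots,x^J$ are linearly independent. Its complement is a finite union of manifolds of codimension greater than $2$. It therefore has zero capacity, and it is removable for divergence form equations with data in $L^2_{loc}$. On $U$ put
\[
t=-D\log r,\qquad e^j=x^j/r^{d_j},\qquad G_{jk}=e^j\cdot e^k,\qquad\hat y=y/r^D .
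\]
Let $\sigma$ be the vector with components $\sigma_0=\sqrt{D/\Gamma}\,\hat y$ and $\sigma_\nu=G_{jk}-G^*_{jk}$, where $j\le k$ and $k\ge1$. Put $m_0=1$ and $m_\nu=(d_j+d_k)/D$ accordingly, and let $\zeta=(\xi,\eta)=\sqrt l\,\sigma$.

Fix $\lambda=e^{-2\pi/D}$, and let the orthogonal group act on all the $x^j$ simultaneously. A function is \emph{invariant} if it is unchanged by this action and by $\delta_\lambda$. It is then a function of $(t,\sigma)$, with period $2\pi$ in $t$. An $\R^l$-valued map $w$ is \emph{equivariant} if it commutes with the action and $w\circ\delta_\lambda=\lambda w$. On $U$ it has the form
\[
w=r\sum_je^jg_j,\qquad g_j\text{ invariant}.
\]

Let $\varrho$ be a positive smooth function on $\R^n\setminus\{0\}$, orthogonally invariant and homogeneous of degree one. Integrals without an indicated domain are taken over $\mathcal M=\{\lambda<\varrho\le1\}$. Our integrands have degree $-Q$ under $\delta_\lambda$, so integration by parts produces no boundary terms. Each of the families $Y,Z^0,\dots,Z^J$ transforms as a vector under the orthogonal group. By averaging and periodizing test maps, it is thus enough to test our equations with equivariant maps multiplied by a weight of degree $-Q$.

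For $1\le m\le J$, direct computation gives
\begin{gather*}
rYt=-De^0,\qquad rY\hat y=\textstyle\sum a_je^j-D\hat ye^0,\qquad rYG_{jk}=e^j+e^k-(d_j+d_k)G_{jk}e^0,\\
rZ^0\hat y=e^0,\qquad rZ^mG_{jk}=\delta_{jm}e^k+\delta_{km}e^j,\\
r\textstyle\sum_iY_ie^k_i=l-d_kG_{0k},\qquad r\sum_iZ_i^me^k_i=l\delta_{mk}.
\end{gather*}
The remaining derivatives of $t$, $\hat y$ and $G$ vanish. Using $\sum a_j=0$, we obtain for functions $f(t,\sigma)$
\begin{equation}\label{Lf}
r^2Lf=l\mathcal Bf+\mathcal L_0f,\qquad \mathcal B=-D\Big(\partial_t+\sum m_\nu\sigma_\nu\partial_{\sigma_\nu}\Big).
\end{equation}
The operator $\mathcal L_0$ does not depend on $l$. Its principal part is the quadratic form $r^2|Xf|^2$. This form is positive definite, because the fields span $\R^n$ on $U$. It equals $D$ for $f=\sigma_0$ at $\sigma=0$. In the formulas above only the coefficients of $e^0$ are nonconstant, and $G_{00}=1$. Hence the second order coefficients of $\mathcal L_0$ are polynomials in $\sigma$ of degree at most $2$, and the first order ones have degree at most $1$.

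By the product rule,
\begin{equation}\label{Lw}
rLw=\sum_je^j\big[l(\mathcal B-Dc_j)g_j+(\mathcal L_1g)_j\big],\qquad rYb=\sum_je^jV_jb
\end{equation}
for equivariant $w$ and invariant $b$. Here $\mathcal L_1$ is a matrix operator with the scalar principal part of $\mathcal L_0$, and the $V_j$ are vector fields in $(t,\sigma)$. Their coefficients are polynomials in $\sigma$, independent of $l$. At $\sigma=0$ we have $V_j\sigma_0=\sqrt{D/\Gamma}\,a_j$.

On the orthogonal complement of $e^0,\dots,e^J$, the matrix $(Y_iw_k)$ acts as multiplication by $\sum g_j$. Splitting its trace accordingly, we get
\begin{equation}\label{div}
\dv w=(l-J-1)\sum g_j+O(|Xw|).
\end{equation}

Finally, let $\Delta=\log\det(x^j\cdot x^k)$ and $\Psi=\operatorname{tr}(SG^{-1})$. Let $\check e_j=\sum_k(G^{-1})_{jk}e^k$ be the dual basis. Then
\[
\nabla_{x^j}\Delta=2r^{-d_j}\check e_j,\qquad
\nabla_{x^k}\cdot\nabla_{x^j}\Delta=2(l-J-2)r^{-d_j-d_k}(G^{-1})_{jk}.
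\]
The first order part of $L$ in the variables $x^j$ is $\sum(d_j-1)r^{d_j-3}x\cdot\nabla_{x^j}$, and it annihilates $\Delta$. Hence
\begin{equation}\label{Delta}
\begin{gathered}
r^2|X\Delta|^2=4\Psi,\qquad r^2L\Delta=2(l-J-2)\Psi,\\
r^2X\Delta\cdot Xf=2\mathcal Bf,\qquad w\cdot Y\Delta=2\textstyle\sum g_j .
\end{gathered}
\end{equation}
Since $g_j=\check e_j\cdot w/r$, we also have $|g|\le C\sqrt\Psi\,|w|/r$. Note that $\Psi=d$ at $\sigma=0$.

\subsection{The weight}

Let $\bar\sigma=(l^{-1}+|\sigma|^2)^{1/2}$ and $2\alpha=l-J-2-2l^{1/4}$. Define
\[
W=(1+\bar\sigma)^{-\sqrt l},\qquad \omega=C_l\,r^{-Q}(\det G)^{-\alpha}W .
\]
By the Wishart formula \cite[Thm. 2.1.14]{Mu}, the image of Lebesgue measure under $(t,\sigma)$ is a multiple of $r^Q(\det G)^{(l-J-2)/2}dt\,d\sigma$. So we can choose $C_l$ such that the image of $\omega\,dx^0\cdots dx^Jdy$ is
\begin{equation}\label{meas}
(\det G/\det G^*)^{l^{1/4}}\,W\,dt\,d\zeta .
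\end{equation}
The ratio of this density to $e^{-\sqrt{1+|\zeta|^2}}$ tends to $1$ uniformly on $|\zeta|\le l^{1/8}$. Everywhere the density is at most $(1+|\zeta|/\sqrt l)^{-\sqrt l/2}$. Thus the measures \eqref{meas} have bounded mass and are tight. Put $\Xi=\min(|\zeta|,l^{1/4})$.

\begin{lemma}\label{weight}
For large $l$ the following holds on $U$.

(i) $\omega\varrho^Q$ is bounded below by a positive constant depending on $l$.

(ii) $-r^2L\omega\ge l\big(c\,\Xi(1+\Psi)-C\big)\omega$.

(iii) $|\dv(\omega w)|\le C\omega\big(|Xw|+\sqrt{l(1+\Psi)}\,|w|/r\big)$ for equivariant $w$.
\end{lemma}

\begin{proof}
On $\{\varrho=1\}$ we have $\det G\le Cr^{-2(d-1)}$, by Hadamard's inequality, and $1+\bar\sigma\le Cr^{-2D}$. So $\omega$ is at least a multiple of $r^{-l+2D\sqrt l}$ there. This proves (i).

Write $\omega=C_le^{-\alpha\Delta}r^{-\alpha'}W$, where $\alpha'=Q-2\alpha d=2dl^{1/4}+O(1)$. The growth of the coefficients of $\mathcal L_0$ and the bound $\bar\sigma\ge l^{-1/2}$ give
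\[
r|X\log W|\le C\sqrt l,\qquad |\mathcal L_0W|\le ClW .
\]
By \eqref{Lf} and \eqref{Delta},
\begin{align*}
\frac{r^2L\omega}{\omega}&=-4\alpha l^{1/4}\Psi+\alpha'(4\alpha+\alpha'+2-l)-(4\alpha-l)\mathcal B\log W+O(l)\\
&=-4\alpha l^{1/4}(\Psi-d)-(4\alpha-l)\mathcal B\log W+O(l).
\end{align*}
Here $4\alpha\ge\frac32l$, and
\[
\mathcal B\log W\ge\frac{\sqrt l\,|\sigma|^2}{\bar\sigma(1+\bar\sigma)}\ge\tfrac12\min(|\zeta|,\sqrt l)-1 .
\]
Where $\Psi\ge2d$, the term containing $\Psi-d$ gives (ii). Where $\Psi<2d$, we use
\[
l^{1/4}(\Psi-d)\ge-Cl^{1/4}\min(|\sigma|,1)=-Cl^{-1/4}\min(|\zeta|,\sqrt l).
\]
This is absorbed by the term containing $\mathcal B\log W$, which then gives (ii).

For (iii), by \eqref{div} and \eqref{Delta},
\[
\omega^{-1}\dv(\omega w)=(l-J-1-2\alpha)\sum g_j+O\big(|Xw|+\sqrt l\,|w|/r\big),
\]
and $l-J-1-2\alpha=1+2l^{1/4}$.
\end{proof}

\subsection{The solution operator}

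Let $E$ be the completion, in the norm
\[
\|w\|_E^2=\int\Big(l^{-1}|Xw|^2+(1+\Xi)(1+\Psi)\frac{|w|^2}{r^2}\Big)\omega ,
\]
of the smooth equivariant maps whose support is a compact subset of $U$ modulo $\delta_\lambda$. Let $\mathbf H$ be the space of pairs $(f,b)\in L^2(\omega)$ with $rf$ equivariant and $b$ invariant. We write $f=\sum e^jf_j$. For $(f,b)\in\mathbf H$ consider
\begin{equation}\label{lin}
-Lw+\kappa l\,w/r^2=lf/r+\mu Yb\qquad\text{in }U .
\end{equation}

Test \eqref{lin} with $l^{-1}\omega\varphi$, $\varphi\in E$. For fixed $l$ the resulting bilinear form is bounded on $E$, since $r|X\log\omega|/\sqrt{1+\Psi}$ is bounded. We have
\[
\int Xw\cdot X(\omega w)=\int\omega|Xw|^2-\tfrac12\int|w|^2L\omega ,
\]
and $\Psi\le2d$ where $\Xi\le1$. So Lemma \ref{weight}(ii) allows us to fix $\kappa$, independent of $l$, such that the form is at least $c\|w\|^2_E$ on the diagonal. By Lemma \ref{weight}(iii) and $\mu\le C\sqrt l$, the right-hand side is at most $C\|(f,b)\|_{\mathbf H}\|\varphi\|_E$. The Lax--Milgram theorem gives a unique solution $w\in E$, and
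\begin{equation}\label{apriori}
\|w\|_E\le C\|(f,b)\|_{\mathbf H}.
\end{equation}
We define
\[
\mathcal K(f,b)=(h,v)=(w/r,\ l^{-1}\dv w).
\]

\begin{lemma}\label{compact}
(i) The operators $\mathcal K:\mathbf H\to\mathbf H$ are bounded uniformly in $l$. For $1\le R\le l^{1/4}$, $\mathcal K$ is the sum of a compact operator and an operator of norm at most $CR^{-1/2}$.

(ii) Let $l\to\infty$, and let $(f_l,b_l)$ be bounded in $\mathbf H$. Then the following holds along a subsequence. In $L^2_{loc}(dt\,d\zeta)$, the components of $f_l$ and $b_l$ converge weakly to some $f_j$ and $b$, the components of $h_l$ converge strongly to some $g_j\in\mathcal X$, and $v_l\to\sum g_j$ strongly. Moreover,
\begin{gather}
\lim_{R\to\infty}\limsup_{l\to\infty}\int_{|\zeta|>R}(|h_l|^2+v_l^2)\,\omega=0,\label{tight}\\
D(\partial_t+\mathcal O+c_j)g_j+\kappa g_j=f_j+D\Lambda_jb ,\label{lim2}
\end{gather}
where $\mathcal O$ and $\Lambda_j$ are as in Lemma \ref{rigid}.
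\end{lemma}

\begin{proof}
Normalize $\|(f,b)\|_{\mathbf H}\le1$. By \eqref{div} and \eqref{apriori},
\[
\int\Big(v-\sum g_j\Big)^2\omega\le\frac Cl,\qquad\int_{|\zeta|>R}(|h|^2+|g|^2)\,\omega\le\frac CR\quad(R\le l^{1/4}).
\]
On $\{|\zeta|\le R\}$, for fixed $l$, Rellich's theorem applies to $g$. This proves (i) and \eqref{tight}.

Near $\sigma=0$, differentiating $g_j=\check e_j\cdot w/r$ gives $r|Xg|\le C(|Xw|+\sqrt l\,|w|/r)$. Hence $g$, $\nabla_\zeta g$ and $l^{-1/2}\partial_tg$ are bounded in $L^2_{loc}(dt\,d\zeta)$. Insert \eqref{Lw} in \eqref{lin}, divide by $l$, and use $\partial_\sigma=\sqrt l\,\partial_\zeta$. We obtain
\[
\partial_tg=B_1+l^{-1/2}\partial_tB_2 ,
\]
where, locally in $\zeta$, $B_1$ is bounded in $L^2_tH^{-1}_\zeta$ and $B_2$ is bounded in $L^2$. So, for every test function $\varphi(\zeta)$, the functions $\int g\varphi\,d\zeta$ are precompact in $L^2(dt)$. Together with the bound on $\nabla_\zeta g$, this gives compactness in $L^2_{loc}$. The limit lies in $\mathcal X$ by \eqref{meas} and Fatou's lemma.

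In the limit, the only terms of $l^{-1}\mathcal L_1$ that survive are the second derivatives in $\zeta$, with their coefficients at $\sigma=0$. Together with $\mathcal B$ they give $-D(\partial_t+\mathcal O)$. Here $A_{00}=1$, and $m_\nu\in I$ for $\nu\ge1$ by \eqref{rates}. Finally, $(\mu/l)V_j$ tends to a constant field $D\Lambda_j$ in $\zeta$, and
\[
D\Lambda_j\xi=\sqrt{D\Gamma}\sqrt{D/\Gamma}\,a_j=Da_j .
\]
This proves \eqref{lim2}.
\end{proof}

\section{A singular solution of the Lam\'e type system}

We look for a solution of \eqref{lame}, with $\beta=\beta_\theta$, of the form
\[
\hat w=(t+D/l)x+w,\qquad w\in E .
\]
Put $v=l^{-1}\dv w$. Then $l^{-1}\dv\hat w=t+v$. Since $L(tx)=-Dl\,x/r^2$ and $Yt=-Dx/r^2$, system \eqref{lame} becomes
\[
-Lw=lf^0/r+\mu Yb,\qquad f^0=-D(1+\mu/l)e^0,\qquad b=v+\theta\cdot\phi(t+v).
\]

Let $\mathcal I_l$ be defined like $\mathcal I$, but integrating only over $|\zeta|\le l^{1/8}$. These functionals are uniformly bounded on $L^2(\omega)$. Define a map of $\mathbf H\times\R^3$ into itself by
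\[
\mathcal F(h,v,\theta)=\Big((h,v)-\mathcal K\big(\kappa h+f^0,\ v+\theta\cdot\phi(t+v)\big),\ \ \mathcal I_lv-\mathcal Iv_*\Big).
\]
A zero of $\mathcal F$ gives a solution $w=rh$. The map $\mathcal F$ is continuous and G\^ateaux differentiable. Its derivative is $\mathcal L[\beta_\theta'(t+v),\phi(t+v)]$, where
\[
\mathcal L[\mathsf m,\psi](\dot h,\dot v,\dot\theta)=\Big((\dot h,\dot v)-\mathcal K(\kappa\dot h,\ \mathsf m\dot v+\dot\theta\cdot\psi),\ \ \mathcal I_l\dot v\Big).
\]

\begin{lemma}\label{inv}
Let $l\to\infty$. Let $\mathsf m_l$ and $\psi_l$ be invariant, with $|\mathsf m_l|,|\psi_l|\le2$. Suppose they converge in $L^2_{loc}(dt\,d\zeta)$ to a function $\mathsf m(t,\xi)$ and to $\psi^*$, respectively. Then, for large $l$, the operators $\mathcal L[\mathsf m_l,\psi_l]$ are invertible, with uniformly bounded inverses.
\end{lemma}

\begin{proof}
By Lemma \ref{compact}(i), these operators are Fredholm of index zero for large $l$. So it suffices to exclude a sequence of unit vectors $(h_l,v_l,\theta_l)$ whose images tend to zero. For such a sequence, $(h_l,v_l)$ differs by $o(1)$ from $\mathcal K(\kappa h_l,\mathsf m_lv_l+\theta_l\cdot\psi_l)$. By Lemma \ref{compact}(ii), a subsequence converges locally to a solution $(g,\theta)$ of \eqref{limit} with $\iota=0$; the terms with $\kappa$ cancel. By Lemma \ref{rigid} this limit is zero. By \eqref{tight} the norms then tend to zero, a contradiction.
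\end{proof}

\begin{proposition}\label{lameprop}
For every large $p$, the map $\mathcal F$ has a zero $(h,v,\theta_0)$ at which its derivative is invertible, and $\sup|\theta_0\cdot\phi'|<\vartheta$.
\end{proposition}

\begin{proof}
By Lemma \ref{inv}, the linear problem
\[
\mathcal L[1,\psi^*]\,\mathbf w_l=\big(\mathcal K(f^0,0),\ \mathcal Iv_*\big)
\]
has uniformly bounded solutions $\mathbf w_l=(h_l,v_l,\theta_l)$. By Lemma \ref{compact}(ii), every limit point solves \eqref{limit} with $\iota=1$ and $\mathsf m=1$. So Lemma \ref{rigid} gives $\theta_l\to\theta^*$, and $v_l\to v^*$ in $L^2_{loc}$. The measures \eqref{meas} are tight, and therefore
\[
\|\mathcal F(\mathbf w_l)\|\le C\|\phi(t+v_l)-\psi^*\|_{L^2(\omega)}\to0 .
\]

Next we claim that there are $R,C>0$ such that, for large $l$, the derivative of $\mathcal F$ has an inverse of norm at most $C$ on the ball of radius $R$ about $\mathbf w_l$. Otherwise there would be points at distance $o(1)$ from $\mathbf w_l$, with $l\to\infty$, at which the inverses do not exist or are unbounded. At these points the coefficients of the derivative converge to $\beta'_{\theta^*}(t+v^*)$ and $\psi^*$. This contradicts Lemma \ref{inv}.

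Theorem \ref{eke} now gives a zero at distance $o(1)$ from $\mathbf w_l$.
\end{proof}

\section{A solution with unbounded horizontal gradient}

We fix $p$ and $l$ as in Proposition \ref{lameprop}. For $1<q<\infty$, let $V^q$ be the completion of the smooth equivariant maps on $\R^n\setminus\{0\}$ in the norm of $HW^{1,q}(\mathcal M)$. It embeds compactly in $L^q(\mathcal M)$, whose norm we denote by $\|\cdot\|_q$. By Lemma \ref{weight}(i), $E\subset V^2$.

Put $\tau=-D\log\varrho$ and $\Theta=Xx$. The matrix $\Theta$ is constant, $|\Theta|^2=l$, and $\Theta\cdot Xw=\dv w$. Since $x\log(r/\varrho)\in V^2$, the solution of \eqref{lame} found above can be written as
\[
\hat w=\tau x+w_0,\qquad w_0\in V^2 .
\]
It solves \eqref{lame} on $\R^n\setminus\{0\}$, because the complement of $U$ is removable.

\medskip
\begin{proof}[Proof of Theorem \ref{model}]
\emph{Step 1: the equation for the perturbation.} For $\varepsilon>0$ and $\theta$ near $\theta_0$, define $F$ by $F(0)=0$ and
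\begin{equation}\label{F}
F'(s)=s^{p-1}\exp\Big(\varepsilon\mu\,\theta\cdot\phi\big(\varepsilon^{-1}\log(s/\sqrt l)\big)\Big).
\end{equation}
Assumption (U) holds when $\varepsilon$ is small. We seek
\[
u=e^{\varepsilon\tau}(x+\varepsilon w),\qquad w\in V^p .
\]
Then $Xu=e^{\varepsilon\tau}(\Theta+\varepsilon P_\varepsilon w)$, where $P_\varepsilon w=Xw+X\tau\otimes(x+\varepsilon w)$. The flux in \eqref{sys} equals
\[
l^{\mu/2}e^{\varepsilon(p-1)\tau}\big(\Theta+\varepsilon\mathcal A_\varepsilon(P_\varepsilon w)\big),
\]
where
\[
\mathcal A_\varepsilon(P)=\frac{e^{\varepsilon\mu(\beta_\theta(\tau+s)-\tau)}(\Theta+\varepsilon P)-\Theta}{\varepsilon},\qquad
s=\frac1\varepsilon\log\frac{|\Theta+\varepsilon P|}{\sqrt l}.
\]
This expression is $2\pi$-periodic in $\tau$. As $\varepsilon\to0$ it converges, uniformly for bounded $P$, to
\[
\mathcal A_0(P)=P+\mu\big(\beta_\theta(\tau+l^{-1}\Theta\cdot P)-\tau\big)\Theta .
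\]
The Jacobian of $\mathcal A_\varepsilon$ is symmetric, with eigenvalues comparable to $|\Theta+\varepsilon P|^{p-2}$. Hence
\begin{gather}
|\mathcal A_\varepsilon(P)|\le C(1+|P|+\varepsilon^{p-2}|P|^{p-1}),\label{growth}\\
(\mathcal A_\varepsilon(P)-\mathcal A_\varepsilon(P'))\cdot(P-P')\ge c\,\varepsilon^{p-2}|P-P'|^p+c\,\mathbf 1_{\{\varepsilon|P'|\le1/2\}}|P-P'|^2 .\label{mono}
\end{gather}

Test \eqref{sys} with $e^{-\varepsilon(p-1)\tau}\varrho^{-Q}\varphi$, where $\varphi$ is equivariant, and use $\int\Theta\cdot X(\varrho^{-Q}\varphi)=0$. We find that $u$ solves \eqref{sys} away from the origin if and only if $\mathcal E_\varepsilon(w,\theta)=0$, where
\[
\mathcal E_\varepsilon(w,\theta)[\varphi]=\int\Big[\mathcal A_\varepsilon(P_\varepsilon w)\cdot(X\varphi+k_\varepsilon X\tau\otimes\varphi)-(p-1)\Theta\cdot(X\tau\otimes\varphi)\Big]\varrho^{-Q}
\]
and $k_\varepsilon=Q/D-\varepsilon(p-1)$. For $\hat w=\tau x+w$, the flux in \eqref{lame} is $\mathcal A_0(P_0w)+(p-1)\tau\Theta$. So $\mathcal E_0=0$ is the weak form of \eqref{lame}, and $\mathcal E_0(w_0,\theta_0)=0$.

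\emph{Step 2: nondegeneracy.} Let $\mathcal D:V^2\times\R^3\to(V^2)^*$ be the G\^ateaux derivative of $\mathcal E_0$ at $(w_0,\theta_0)$. Since $\beta_{\theta_0}'>0$, the operator $\mathcal D(\cdot,0)$ satisfies G\aa rding's inequality. Hence $\mathcal D$ is Fredholm of index $3$.

Let $rf$ be smooth and equivariant, with compact support in $U$ modulo $\delta_\lambda$. By Proposition \ref{lameprop}, the derivative of $\mathcal F$ takes the value $(\mathcal K(f,0),0)$. This means that the functional $\varphi\mapsto l\int f\cdot\varphi\,r^{-1}\varrho^{-Q}$ is in the range of $\mathcal D$. Such functionals are dense in $(V^2)^*$. Thus $\mathcal D$ is onto, and its kernel has dimension $3$. Choose a continuous linear map $\Pi:L^2(\mathcal M)\times\R^3\to\R^3$ that is injective on this kernel.

We claim that there is a small $R>0$ such that the system
\begin{equation}\label{hom0}
s\,\mathcal E_0(w_0+\dot w,\theta_0+\dot\theta)+(1-s)\mathcal D(\dot w,\dot\theta)=0,\qquad\Pi(\dot w,\dot\theta)=0
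\end{equation}
has no solution with $s\in[0,1]$ and $\|\dot w\|_2+|\dot\theta|=R$.

Suppose there are solutions with $R\to0$. Subtracting $s\,\mathcal E_0(w_0,\theta_0)=0$, we can write the first equation as a linear one. It has the form of $\mathcal D(\dot w,\dot\theta)=0$, with $\beta'_{\theta_0}$ replaced by a mean value of derivatives $\beta'$, which lies in $[\frac12,\frac32]$. G\aa rding's inequality shows that $\dot w/R$ is bounded in $V^2$. In particular $\dot w\to0$ in $V^2$, so the coefficients converge in measure to those of $\mathcal D$. A weak limit of $(\dot w,\dot\theta)/R$ is then a nonzero element of $\ker\mathcal D\cap\ker\Pi$, which is impossible. We fix such an $R$, so small that $\sup|\theta\cdot\phi'|\le\vartheta$ for $|\theta-\theta_0|\le R$.

\emph{Step 3: Galerkin approximation.} Let $V_k$ be increasing finite dimensional spaces of smooth equivariant maps, with union dense in $V^p$. Choose $w^k\in V_k$ with $w^k\to w_0$ in $V^2$. Put
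\[
\mathcal H(w,\theta)=s\,\mathcal E_\varepsilon(w,\theta)+(1-s)\mathcal D(w-w^k,\theta-\theta_0),
\]
and consider, for $(w,\theta)\in V_k\times\R^3$, the system
\begin{equation}\label{gal}
\mathcal H(w,\theta)\big|_{V_k}=0,\qquad\Pi(w-w^k,\theta-\theta_0)=0 .
\end{equation}

Suppose $(w,\theta)$ is a solution in the ball $\|w-w^k\|_2+|\theta-\theta_0|\le R$. By compactness of the embedding, for every $\delta>0$,
\begin{equation}\label{ehr}
\|w\|_p^p\le\delta\|Xw\|_p^p+C_\delta\|w\|_2^p .
\end{equation}
Testing \eqref{gal} with $w$, and using \eqref{growth}, \eqref{mono} with $P'=0$, and \eqref{ehr}, we obtain
\begin{equation}\label{bd}
\|Xw\|_2^2+s\,\varepsilon^{p-2}\|Xw\|_p^p\le C .
\end{equation}

We claim that, for all small $\varepsilon$ and all large $k$, there is no solution on the boundary of the ball, for any $s\in[0,1]$. Otherwise take a sequence of such solutions with $\varepsilon\to0$ and $k\to\infty$. We may assume that $s$ and $\theta$ converge, and that $w\to\bar w$ weakly in $V^2$ and strongly in $L^2$. By \eqref{ehr} and \eqref{bd}, $s\varepsilon^{p-2}\|w\|_p^p\to0$. By H\"older's inequality,
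\begin{equation}\label{small}
s\,\varepsilon^{p-2}\int|P_\varepsilon w|^{p-1}(1+|w|)\to0 .
\end{equation}

Fix $\tilde w\in\bigcup V_k$ with $\|\tilde w-\bar w\|_{V^2}\le1$. For large $k$ we have $\mathcal H(w,\theta)[w-\tilde w]=0$. Subtract $\mathcal H(\tilde w,\theta)[w-\tilde w]$ from this identity. Then \eqref{growth}, \eqref{mono} and \eqref{small} give
\[
c\|X(w-\tilde w)\|_2^2\le-\mathcal H(\tilde w,\theta)[w-\tilde w]+C\|w-\tilde w\|_2+o(1),
\]
with $C$ independent of $\tilde w$. Since $\tilde w$ is smooth, $\mathcal A_\varepsilon(P_\varepsilon\tilde w)$ converges uniformly. Therefore
\[
\limsup\|X(w-\tilde w)\|_2^2\le C\|\bar w-\tilde w\|_{V^2}.
\]
Letting $\tilde w\to\bar w$, we see that $w\to\bar w$ strongly in $V^2$. By \eqref{growth} and \eqref{small}, the fluxes $s\mathcal A_\varepsilon(P_\varepsilon w)$ converge in $L^1$. So the limit solves \eqref{hom0}, and it lies on the sphere of radius $R$. This contradicts Step 2 and proves the claim.

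For $s=0$, system \eqref{gal} is linear in $(w-w^k,\theta-\theta_0)$ and has no solution on the sphere. Its Brouwer degree on the ball is thus $\pm1$. Hence, for every small $\varepsilon$ and every large $k$, \eqref{gal} has a solution in the ball with $s=1$.

Now keep $\varepsilon$ fixed and let $k\to\infty$. By \eqref{bd}, a subsequence of these solutions converges weakly in $V^p$ and strongly in $L^p$. The same comparison argument, now with the first term on the right of \eqref{mono}, gives strong convergence in $V^p$. We obtain $(w,\theta)\in V^p\times\R^3$ with
\[
\mathcal E_\varepsilon(w,\theta)=0,\qquad\|w-w_0\|_2+|\theta-\theta_0|\le R .
\]

\emph{Step 4: conclusion.} Take $F$ as in \eqref{F} with this $\theta$, and put $\gamma=1-D\varepsilon$. The map
\[
u=\varrho^{-D\varepsilon}(x+\varepsilon w)
\]
solves \eqref{sys} away from the origin and satisfies \eqref{self}. Since $\|w\|_2\le C$, it is not identically zero for small $\varepsilon$. By \eqref{self} it is then not constant, so $Xu\not\equiv0$. For every $q$,
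\[
\int_{\{\varrho\le\lambda^j\}}|Xu|^q=\sum_{k\ge j}\lambda^{k(Q-q(1-\gamma))}\int_{\mathcal M}|Xu|^q .
\]
This is finite for $q=p$ when $\varepsilon$ is small. It is infinite for $q\ge Q/(1-\gamma)$, whatever $j$ is.

It remains to remove the origin. Cutting off a test map at $\varrho\approx\lambda^k$ produces an error $O(\lambda^{k(Q-1-(p-1)(1-\gamma))})$ in the weak form of \eqref{sys}. It produces an error $O(\lambda^{k(Q-1+\gamma)})$ in the definition of $Xu$. Both tend to zero as $k\to\infty$. Hence $u\in HW^{1,p}_{loc}(\R^n;\R^l)$, and $u$ is a weak solution on the whole space. Since $\varepsilon$ is any sufficiently small positive number, $\gamma$ is any number less than $1$ and sufficiently close to it.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} S. Biagi, A. Bonfiglioli, The existence of a global fundamental solution for homogeneous H\"ormander operators via a global lifting method, Proc. London Math. Soc. 114 (2017), 855--889.

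\bibitem{Br} F. E. Browder, Fixed point theory and nonlinear problems, Bull. Amer. Math. Soc. 9 (1983), 1--39.

\bibitem{C} L. Capogna, Regularity for quasilinear equations and 1-quasiconformal maps in Carnot groups, Math. Ann. 313 (1999), 263--295.

\bibitem{CCZ} L. Capogna, G. Citti, X. Zhong, Regularity theory of quasilinear elliptic and parabolic equations in the Heisenberg group, arXiv:2212.10605.

\bibitem{CG} L. Capogna, N. Garofalo, Regularity of minimizers of the calculus of variations in Carnot groups via hypoellipticity of systems of H\"ormander type, J. Eur. Math. Soc. 5 (2003), 1--40.

\bibitem{CM} G. Citti, S. Mukherjee, Regularity of quasi-linear equations with H\"ormander vector fields of step two, Adv. Math. 408 (2022).

\bibitem{Da} B. Davey, Parabolic theory as a high-dimensional limit of elliptic theory, Arch. Ration. Mech. Anal. 228 (2018), 159--196.

\bibitem{DM} E. DiBenedetto, J. Manfredi, On the higher integrability of the gradient of weak solutions of certain degenerate elliptic systems, Amer. J. Math. 115 (1993), 1107--1134.

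\bibitem{DSV} L. Diening, B. Stroffolini, A. Verde, Everywhere regularity of functionals with $\varphi$-growth, Manuscripta Math. 129 (2009), 449--481.

\bibitem{E} I. Ekeland, An inverse function theorem in Fr\'echet spaces, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011), 91--105.

\bibitem{Fo} A. F\"oglein, Partial regularity results for subelliptic systems in the Heisenberg group, Calc. Var. Partial Differential Equations 32 (2008), 25--51.

\bibitem{F} G. B. Folland, On the Rothschild--Stein lifting theorem, Comm. Partial Differential Equations 2 (1977), 165--191.

\bibitem{H} L. H\"ormander, Hypoelliptic second order differential equations, Acta Math. 119 (1967), 147--171.

\bibitem{MZZ} G. Mingione, A. Zatorska-Goldstein, X. Zhong, Gradient regularity for elliptic equations in the Heisenberg group, Adv. Math. 222 (2009), 62--129.

\bibitem{Mu} R. J. Muirhead, Aspects of Multivariate Statistical Theory, Wiley, 1982.

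\bibitem{MZ} S. Mukherjee, X. Zhong, $C^{1,\alpha}$-regularity for variational problems in the Heisenberg group, Anal. PDE 14 (2021), 567--594.

\bibitem{N} J. Ne\v cas, Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity, in: Theory of Nonlinear Operators, Akademie-Verlag, Berlin, 1977, 197--206.

\bibitem{P} G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.

\bibitem{RS} L. P. Rothschild, E. M. Stein, Hypoelliptic differential operators and nilpotent groups, Acta Math. 137 (1976), 247--320.

\bibitem{Ru} W. Rudin, Real and Complex Analysis, 3rd ed., McGraw-Hill, 1987.

\bibitem{Sh} E. Shores, Hypoellipticity for linear degenerate elliptic systems in Carnot groups and applications, arXiv:math/0502569.

\bibitem{SY} V. \v Sver\'ak, X. Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals, Proc. Natl. Acad. Sci. USA 99 (2002), 15269--15276.

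\bibitem{U} K. Uhlenbeck, Regularity for a class of non-linear elliptic systems, Acta Math. 138 (1977), 219--240.

\bibitem{Z} X. Zhong, Regularity for variational problems in the Heisenberg group, arXiv:1711.03284.

\bibitem{ZBN} M. Zhu, M. Bramanti, P. Niu, Interior $HW^{1,p}$ estimates for divergence degenerate elliptic systems in Carnot groups, arXiv:1203.6474.

\end{thebibliography}
\end{document}
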